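\documentclass[11pt,reqno]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\GO}{\mathbb{G}_\Omega}
\newcommand{\U}{\mathcal{U}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\rad}{{\rm rad}}
\newcommand{\step}[2]{\smallskip\noindent$\bullet~$\textsc{Step #1. }\textit{#2}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{\bf Non-radial Anomalous Profiles and\\ Non-universal Extinction Rates\\ for the Fast Diffusion Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
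\maketitle

\begin{abstract}
We study how bounded solutions of finite mass of $u_t=\Delta u^m$ vanish when $m$ lies below the Sobolev exponent $m_s=\frac{N-2}{N+2}$, $N\ge3$. Radial solutions on $\RR^N$ are described by a single self-similar profile, whose exponent is anomalous. Whether this profile and its extinction rate also describe non-radial solutions has been an open problem.

We give a negative answer. For $m$ slightly below $m_s$ we construct non-radial self-similar solutions of finite mass, and we compute their exponents to leading order. When $N\ge5$, a single value of $m$ carries infinitely many different exponents.

We then show that every such profile is the extinction profile of a solution with smooth and compactly supported datum, both on $\RR^N$ and for the Dirichlet problem on any smooth bounded domain. Hence infinitely many extinction rates occur on the same domain, and they accumulate at the separable rate $1/(1-m)$. Universality also fails, on $\RR^N$ and on balls, in the whole range $0<m<\frac{N-3}{N+1}$.

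The proofs rely on the dual formulation of the equation and on the Green function method.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

We consider nonnegative solutions of the Fast Diffusion Equation
\begin{equation}\label{FDE}\tag{FDE}
u_t=\Delta u^m
\end{equation}
in dimension $N\ge3$, posed either on $\RR^N$ or on a smooth bounded domain with zero boundary data. Two exponents organize the theory:
\[
m_c=\frac{N-2}{N}\qquad\mbox{and}\qquad m_s=\frac{N-2}{N+2}\,.
\]
When $0<m<m_c$, bounded solutions of finite mass vanish identically at a finite time $T$ in both settings, see \cite{V}. We are interested in the rate at which they do so.

\medskip\noindent\textbf{Anomalous exponents and the question of universality. }On $\RR^N$ the natural candidates to describe extinction are the self-similar solutions
\begin{equation}\label{SS}
\U(t,x)=(T-t)^{\alpha}f\Big(\frac{x}{(T-t)^{\beta}}\Big),\qquad \alpha=\frac{1-2\beta}{1-m}\,.
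\end{equation}
Mass is not conserved, and no dimensional argument fixes $\beta$. King \cite{K} found by formal methods that $\beta$ is selected by the fast decay $f^m\asymp|y|^{2-N}$. Peletier and Zhang \cite{PZ} proved that among \emph{radial} profiles there is exactly one such exponent. Galaktionov and Peletier \cite{GP} proved that the corresponding solution attracts radial solutions with sufficiently fast decay. At $m=m_s$, del Pino and S\'aez \cite{dPS} removed the symmetry assumption. Other rates are known for data with slowly decaying tails \cite{DS,FVWY}, but those solutions have infinite mass.

This leaves the following question.
\begin{quote}\it
Do all bounded solutions of finite mass, radial or not, vanish with the profile and the rate of King, Peletier and Zhang?
\end{quote}
The determination of the asymptotic profiles of non-radial solutions for $m\ne m_s$ is recorded as an open problem, for instance, in the introduction of \cite{IS}.

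\medskip\noindent\textit{The situation on bounded domains. }For $m>m_s$ all solutions vanish at the separable rate $(T-t)^{1/(1-m)}$, and their fine behaviour is well understood, see \cite{BH,BF1} and the survey \cite{BF2}. For $m=m_s$, Sire, Wei and Zheng \cite{SWZ} built concentrating solutions whose rate has a logarithmic correction. Much less is known for $m<m_s$. The estimates of \cite{BII,BF2} identify the behaviour at the boundary but not the extinction rate, and on star-shaped domains there are no bounded separable solutions. Formal analysis suggests concentration with the radial anomalous exponent, so the same question arises.

\medskip\noindent\textbf{Main results: extinction is not universal below $m_s$. }We answer the question in the negative, in both settings. First, we prove that neither the profile nor the exponent is unique once radial symmetry is dropped. For $m$ slightly below $m_s$ there are fast decaying profiles with $k$ peaks on a circle, and for $N\ge5$ they exist for all $k\ge2$ at the same value of $m$ (Theorem \ref{Thm.profiles}). Second, we prove that for $m<m_s$ \emph{every} fast decaying profile describes the extinction of some solution on \emph{every} smooth bounded domain. On rotationally invariant domains, profiles of lower dimension occur as well and produce extinction along spheres (Theorem \ref{Thm.real}). The consequences for the rates are collected in Theorem \ref{Thm.rates}.

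The mechanism behind the new profiles is the following. Slightly below $m_s$, an isolated peak looks like a Sobolev extremal and slowly narrows. The tails of the other peaks tend to widen it, and they also pull it towards the centre of the circle. For one value of the radius the two effects on the width almost cancel, and the peaks shrink at the same relative speed as the circle.

\medskip\noindent\textbf{About the method. }We use the Green function method of Bonforte and V\'azquez \cite{BV}, in the form given to it for fast diffusion by Bonforte, Ibarrondo and Ispizua \cite{BII}. It combines the equation for the potential of $u$, which goes back to Pierre \cite{P}, with the time monotonicity of B\'enilan and Crandall \cite{BC}. In \cite{BII} this yields smoothing effects and boundary estimates. Here it has two roles. In the elliptic part, the dual form of the profile equation has a $C^1$ nonlinearity in every dimension, and it gives an exact formula for $\beta$. This formula is needed because, for large $k$, the exponent is far smaller than the errors in the construction. In the parabolic part, we only have to control potentials in a weighted uniform norm, and the pointwise estimate of \cite{BII} converts this into control of $u$ itself.

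Several other tools are borrowed. The Lyapunov--Schmidt reduction on a ring of bubbles, with weights adapted to the ring, follows Wei and Yan \cite{WY}. The balance between a slightly supercritical power and the interaction of bubbles appears in the work of del Pino, Felmer and Musso \cite{dPFM} on perforated domains. The topological selection of unstable modes is in the spirit of \cite{BK,MZ}. Singularities on a sphere with a lower dimensional profile were constructed by Rapha\"el \cite{R} for the nonlinear Schr\"odinger equation.

\section{Preliminaries and main results}

\subsection{Main assumptions and the dual formulation}\label{ssec.ass}

Throughout, $\Omega$ is either $\RR^N$ or a smooth bounded domain of $\RR^N$, and in the second case $u=0$ on $\partial\Omega$. We write $\GO$ for the inverse of $-\Delta$ on $\Omega$ with zero data on the boundary or at infinity, and $\G$ for the Newtonian potential on the whole space.

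We use the following standard facts for $0<m<m_c$, see \cite{V,BF2,BII}. A bounded, compactly supported datum $u(t_0)\ge0$ generates a unique solution $u\in C([t_0,\infty):L^1(\Omega))$. The flow is a contraction in $L^1$ and does not increase the $L^\infty$ norm. A nontrivial solution is smooth and positive in $(t_0,T)\times\Omega$, where $T<\infty$ is its extinction time. The function $(t-t_0)^{-1/(1-m)}u(t,x)$ is nonincreasing in $t$, cf. \cite{BC}. Finally, the potential $U=\GO u$ is continuous, vanishes on $\partial\Omega$ or at infinity, and solves the dual equation
\begin{equation}\label{dual}\tag{FDE$^*$}
U_t=-u^m,\qquad -\Delta U=u\,.
\end{equation}

\noindent\textbf{Notations. }We set $p=1/m$, $p_s=1/m_s$ and $\la y\ra=(1+|y|^2)^{1/2}$. We write $a\asymp b$ when $a/b$ lies between two positive constants.

\subsection{Self-similar profiles and symmetry breaking}

We shall need profiles in dimensions $n\le N$.

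\begin{definition}[Profiles]\label{Def.profile}
Let $n\ge3$ and $0<m<\frac{n-2}{n}$. A \emph{profile in $\RR^n$ with exponent $\beta$} is a smooth function $f>0$ such that, with $\alpha=\frac{1-2\beta}{1-m}$,
\begin{equation}\label{prof}
-\Delta f^m=\alpha f-\beta\,y\cdot\nabla f\quad\mbox{in }\RR^n,\qquad f^m\asymp\la y\ra^{2-n}.
\end{equation}
\end{definition}

Every profile gives, through \eqref{SS}, a bounded solution of finite mass. We recall the known result.

\begin{theorem}[Peletier--Zhang \cite{PZ}, see also {\cite[Section 7.2]{V}}]\label{Thm.PZ}
Let $n\ge3$ and $0<m<\frac{n-2}{n}$. There is exactly one exponent $\beta_\rad(n)$ for which a radial profile in $\RR^n$ exists.
\end{theorem}

Our first main result shows that this uniqueness is due to the symmetry. For $k\ge2$ let
\[
L_k=\sum_{j=1}^{k-1}\Big(2\sin\frac{\pi j}{k}\Big)^{2-N},\qquad\mbox{so that}\qquad L_k\ge\Big(\frac{k}{2\pi}\Big)^{N-2}.
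\]

\begin{theorem}[Non-radial anomalous profiles]\label{Thm.profiles}
Let $N\ge3$, $k\ge2$ and $\varepsilon=\frac1m-\frac1{m_s}$. There is $\varepsilon_0>0$ such that for $0<\varepsilon<\varepsilon_0$ there exists a non-radial profile in $\RR^N$, invariant under a rotation of angle $2\pi/k$, with exponent
\begin{equation}\label{betak}
\beta_k=\big(\mathsf c_N+o(1)\big)\,L_k^{-\frac{2}{N-2}}\,\varepsilon^{\frac{N}{N-2}}\qquad\mbox{as }\varepsilon\to0^+,
\end{equation}
where $\mathsf c_N>0$ depends only on $N$. If $N\ge5$, then $\varepsilon_0$ is independent of $k$ and the term $o(1)$ is uniform in $k$.
\end{theorem}

By contrast $\beta_\rad(N)\ge c\,\varepsilon$, see Remark \ref{Rem.rad}. For small $\varepsilon$, none of the $\beta_k$ is the radial exponent.

\subsection{Extinction profiles and extinction rates}

Let $3\le n\le N$. We prescribe a concentration set $\Sigma\subset\Omega$ of codimension $n$, and normal coordinates $z(x)\in\RR^n$, in one of two ways.
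\begin{itemize}
\item[(S1)] $n=N$, $\Sigma=\{x_0\}$ is any point of $\Omega$, and $z(x)=x-x_0$.
\item[(S2)] $n<N$, $x=(x',x'')\in\RR^{N-n+1}\times\RR^{n-1}$, and $\Omega$ is invariant under rotations of $x'$. The set $\Sigma$ is the sphere $\{|x'|=r_0,\ x''=0\}$ with $r_0>0$, and $z(x)=(|x'|-r_0,x'')$.
\end{itemize}
In both cases $|z(x)|={\rm dist}(x,\Sigma)$.

\begin{theorem}[Every profile occurs]\label{Thm.real}
Assume {\rm(S1)} or {\rm(S2)}, let $0<m<\frac{n-2}{n+2}$, and let $f$ be any profile in $\RR^n$, with exponent $\beta$. There is $0\le u_0\in C_c^\infty(\Omega)$ whose solution has extinction time $T>0$ and satisfies
\begin{equation}\label{real}
\sup_{x\in\Omega}\Big|\frac{u(t,x)}{(T-t)^{\alpha}}-f\Big(\frac{z(x)}{(T-t)^\beta}\Big)\Big|\le C\,(T-t)^{\gamma}
\end{equation}
for some $C,\gamma>0$ and all $t<T$ close to $T$.
\end{theorem}

Let $\mathcal A(\Omega,m)$ be the set of \emph{exact extinction rates}. It consists of the numbers $\alpha$ such that, for some $0\le u_0\in C^\infty_c(\Omega)$, the quantity $(T-t)^{-\alpha}\|u(t)\|_\infty$ has a finite positive limit as $t\to T^-$. Universality would force this set to be a single point.

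\begin{theorem}[Non-universality of the extinction rate]\label{Thm.rates}\
\begin{enumerate}
\item[\rm(i)] Let $N\ge5$. There is $m_0=m_0(N)<m_s$ such that, for all $m\in(m_0,m_s)$ and all $\Omega$, the set $\mathcal A(\Omega,m)$ is infinite. It contains a strictly increasing sequence that converges to $\frac1{1-m}$.
\item[\rm(ii)] Let $N\in\{3,4\}$ and $K\in\mathbb N$. There is $m_0=m_0(N,K)<m_s$ such that, for all $m\in(m_0,m_s)$ and all $\Omega$, the set $\mathcal A(\Omega,m)$ has at least $K$ elements.
\item[\rm(iii)] Let $N\ge4$, $0<m<\frac{N-3}{N+1}$, and let $\Omega$ be $\RR^N$ or a ball. Then $\mathcal A(\Omega,m)$ contains the numbers
\[
\frac{1-2\beta_\rad(n)}{1-m}\,,\qquad n\in\mathbb N,\quad \frac{2(1+m)}{1-m}<n\le N.
\]
They are pairwise different, and there are at least two of them.
\end{enumerate}
\end{theorem}

\begin{remark}
(i) On a bounded domain every solution satisfies $\|u(t)\|_\infty\ge c\,(T-t)^{1/(1-m)}$, by the bound on the extinction time in \cite{BII}. In the range of part (i), no smaller exponent can replace $1/(1-m)$ in this inequality, even on a ball.

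\noindent(ii) We make no claim about the stability of these solutions, and we do not classify all profiles. On $\RR^N$ and on balls, we leave undecided the exponents $m\in[\frac{N-3}{N+1},m_s)$ that are not close to $m_s$. The range $m>m_s$ is not considered here.
\end{remark}

\section{Two consequences of the dual formulation}

\subsection{The pointwise estimate}

The next lemma is a form of the fundamental pointwise estimate of \cite{BII}.

\begin{lemma}[From the potential to the solution]\label{Lem.point}
Let $u$ be a solution defined from the time $t_0$ on, and let $0<\tau<t-t_0$. Then
\begin{equation}\label{point}
\Big(\frac{t-t_0}{t+\tau-t_0}\Big)^{\frac m{1-m}}\frac{U(t)-U(t+\tau)}{\tau}\le u^m(t)\le
\Big(\frac{t-t_0}{t-\tau-t_0}\Big)^{\frac m{1-m}}\frac{U(t-\tau)-U(t)}{\tau}\,.
\end{equation}
In particular $u^m(t)\le C\,U(t_0)/(t-t_0)$, with $C=C(m)$.
\end{lemma}

\begin{proof}
By \eqref{dual}, the two difference quotients are the means of $u^m$ over $(t,t+\tau)$ and over $(t-\tau,t)$. The time monotonicity compares these means with $u^m(t)$. For the last claim take $\tau=(t-t_0)/2$ and use that $U$ is nonnegative and nonincreasing.
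\end{proof}

\subsection{The dual profile equation and a formula for the exponent}

The dual form of \eqref{prof} is
\begin{equation}\label{dualprof}
-\Delta F=v^p,\qquad v=F-\mu\,y\cdot\nabla F\qquad\mbox{in }\RR^n.
\end{equation}
Indeed, \eqref{dualprof} gives $-\Delta v=(1-2\mu)v^p-\mu\,y\cdot\nabla v^p$. Hence, if $v$ is smooth, $v\asymp\la y\ra^{2-n}$ and $1-m+2m\mu>0$, then
\begin{equation}\label{corr}
f(y)=v^p(\sqrt A\,y),\qquad A=\frac1{1-m+2m\mu}\,,\qquad\beta=\mu A,
\end{equation}
defines a profile with exponent $\beta$, and $A=\alpha+2\beta$.

Let $\Lambda=y\cdot\nabla+\frac{n-2}2$. It generates the dilations that preserve the Dirichlet product $(\phi,\psi)_D=\int\nabla\phi\cdot\nabla\psi$, so it is antisymmetric for this product. From $-\Delta\Lambda\G g={\rm div}(yg)-\frac{n-2}2g$ and Hardy's inequality we get
\begin{equation}\label{hardy}
\|\nabla\G g\|_2+\|\nabla\Lambda\G g\|_2\le C\,\big\||y|\,g\big\|_2\,.
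\end{equation}

\begin{lemma}[Formula for the exponent]\label{Lem.id}
Let $f$ be a profile in $\RR^n$. Then $\alpha>0$, and both $w=f^m$ and $w=\G f$ satisfy
\begin{equation}\label{decay}
|w|+\la y\ra|\nabla w|\le C\la y\ra^{2-n}.
\end{equation}
Moreover, $f$ comes through \eqref{corr} from a solution $F=\G v^p$ of \eqref{dualprof} with $\mu<1/2$, and
\begin{equation}\label{identity}
\mu\,\|\nabla\Lambda F\|_2^2=\Big(\frac{n-2}2-\frac n{p+1}\Big)\int_{\RR^n}v^{p+1}\,.
\end{equation}
In particular, $\beta>0$ when $m<\frac{n-2}{n+2}$.
\end{lemma}

\begin{proof}
The function $w=f^m$ solves $\Delta w-\beta p\,w^{p-1}y\cdot\nabla w+\alpha w^{p-1}w=0$, and $|y|^2w^{p-1}$ is bounded. Interior estimates on balls of radius $\la y\ra/2$ give \eqref{decay} for $f^m$. Since $w$ attains its maximum, the strong maximum principle gives $\alpha>0$. For $\G f$, \eqref{decay} follows from $f\le C\la y\ra^{-(n-2)p}$ and $(n-2)p>n$.

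Let $A=\alpha+2\beta$. The functions $f^m$ and $A\,\G f-\beta\,y\cdot\nabla\G f$ have the same Laplacian and vanish at infinity, so they coincide. Evaluating at a maximum point of $\G f$ shows that $A>0$. After the dilation in \eqref{corr} we obtain \eqref{dualprof} with $\mu=\beta/A$, and $1-2\mu=\alpha/A>0$.

By \eqref{hardy} and \eqref{decay}, the functions $F$, $v$, $\Lambda F$ and $\Lambda v$ have finite Dirichlet energy. Since $(\Lambda F,F)_D=0$ and $v=(1+\frac{n-2}2\mu)F-\mu\Lambda F$, we have
\[
\Big(\frac{n-2}2-\frac n{p+1}\Big)\int v^{p+1}=\int v^p\Lambda v=(F,\Lambda v)_D=-(\Lambda F,v)_D=\mu\,\|\nabla\Lambda F\|_2^2\,.\qedhere
\]
\end{proof}

\section{Non-radial profiles. Proof of Theorem \ref{Thm.profiles}}

In this section $n=N$ and $p=p_s+\varepsilon$. \emph{If $N\ge5$, all constants and all terms $o(\cdot)$ are uniform in $k$. If $N=3,4$, they may depend on $k$.} They are always uniform in the parameters $R$ and $\mu$ introduced below.

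\subsection{The approximate solution}

Let $Q=a_N\la y\ra^{2-N}$, with $a_N>0$ such that $-\Delta Q=Q^{p_s}$, and set $Z_0=\Lambda Q$ and $Z_1=\partial_1Q$. We use the nondegeneracy of $Q$, see \cite{BE}: the solutions of $-\Delta\phi=p_sQ^{p_s-1}\phi$ in $\dot H^1(\RR^N)$ are the linear combinations of $Z_0,\partial_1Q,\dots,\partial_NQ$.

For $j=1,\dots,k$ let $e_j=(\cos\frac{2\pi(j-1)}k,\sin\frac{2\pi(j-1)}k,0,\dots,0)$, and define
\[
\xi_j=Re_j,\qquad Q_j=Q(\cdot-\xi_j),\qquad W=\sum_jQ_j,\qquad S=\sum_{j\ne1}|\xi_j-\xi_1|^{2-N}=L_kR^{2-N}.
\]
The parameters $(R,\mu)$ range over the set
\begin{equation}\label{box}
\frac{S_N}2\le\frac S\varepsilon\le2S_N,\qquad -1\le\frac{\mu R}\varepsilon\le1,\qquad\mbox{where}\quad S_N=\frac{\int Q^{p_s+1}}{(p_s+1)\,a_N\int Q^{p_s}}\,.
\end{equation}
Fix $\tau=5/4$ if $N\ge5$ and $\tau=1/4$ if $N=3,4$, and let $\sigma=\frac{N-2}2+\tau$. Note that $\sigma<N-2$. Our weights are
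\[
q_j=\la y-\xi_j\ra^{-1},\qquad\omega=\sum_jq_j^\sigma,\qquad\rho=\sum_jq_j^{\sigma+2}.
\]
Let $X$ be the space of continuous functions that are even in $y_2,\dots,y_N$, are invariant under the rotation of angle $2\pi/k$ in the $(y_1,y_2)$-plane, and have finite norm $\|g\|=\sup|g|/\rho$. Since $0<\sigma<N-2$,
\begin{equation}\label{Gg}
|\G g|\le C\|g\|\,\omega,\qquad|\nabla\G g|\le C\|g\|\sum_jq_j^{\sigma+1}.
\end{equation}
We shall also use the elementary bound
\begin{equation}\label{conv}
\int_{\RR^N}q_i^a\,q_j^b\le C\la\xi_i-\xi_j\ra^{N-a-b}\qquad\mbox{for }a,b<N<a+b.
\end{equation}

Let $d=|\xi_2-\xi_1|$. Since $|\xi_j-\xi_1|\ge c\,d\min\{j-1,k-j+1\}$, we have
\begin{equation}\label{sums}
\sum_{j\ne1}|\xi_j-\xi_1|^{-b}\le Cd^{-b}\qquad\mbox{for }b\ge\tau.
\end{equation}
This is uniform in $k$ when $\tau>1$, and it is the only source of the distinction between dimensions. In particular $d^{2-N}\asymp S\asymp\varepsilon$, and $R\ge d/2\to\infty$ as $\varepsilon\to0$.

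Let $\Omega_1$ be the set of points for which $\xi_1$ is the nearest centre. In $\Omega_1$ we have $q_j\le\min\{q_1,2/|\xi_j-\xi_1|\}$ for $j\neq1$, so that
\begin{equation}\label{sector}
\sum_{j\ne1}q_j^a\le Cd^{-b}q_1^{a-b}\quad\mbox{in }\Omega_1,\qquad\mbox{for }\tau\le b\le a.
\end{equation}
By symmetry it follows that $\sum_jq_j^\tau\le C$ on $\RR^N$.

\begin{lemma}[Size of the error]\label{Lem.err}
There are $c>0$ and $\vartheta\in(\frac12,1]$, depending only on $N$, such that
\begin{equation}\label{weights}
W\le C\omega,\qquad\omega^{p}+\omega^{p_s}\le C\rho,\qquad W^{p-1}\omega\le C\big(\max_jq_j\big)^c\rho,
\end{equation}
and the error $E_0=W^p-\sum_jQ_j^{p_s}$ satisfies $\|E_0\|\le C\varepsilon^\vartheta$.
\end{lemma}

\begin{proof}
H\"older's inequality gives, for any set of indices and any $a\ge\sigma$,
\begin{equation}\label{holder}
\Big(\sum q_j^a\Big)^p\le\rho\,\Big(\sum q_j^{b}\Big)^{p-1},\qquad b=\frac{ap-\sigma-2}{p-1}\ge\sigma-\frac2{p-1}\ge\tau.
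\end{equation}
The same holds with $p_s$ in place of $p$. Taking $a=\sigma$ proves the second bound in \eqref{weights}. The other two follow from $W\le C(\max_jq_j)^{N-2-\sigma}\omega$.

Next, $\sum_j|Q_j^p-Q_j^{p_s}|\le C\varepsilon\sum_jq_j^{N+2}(1+|\log q_j|)\le C\varepsilon\rho$. By symmetry it remains to work in $\Omega_1$. With $W'=W-Q_1$ we have
\[
0\le W^p-\sum_jQ_j^p\le C\big(Q_1^{p-1}W'+(W')^p\big).
\]
We apply \eqref{holder} to the indices $j\ne1$ with $a=N-2$, and then \eqref{sector}. This gives $(W')^p\le Cd^{\sigma+2-(N-2)p}\rho\le Cd^{\sigma-N}\rho$. For $b=\min\{N-2,N-\sigma\}\ge\tau$, \eqref{sector} gives $Q_1^{p-1}W'\le Cd^{-b}q_1^{N+2-b}\le Cd^{-b}\rho$. The claim follows with $\vartheta=b/(N-2)$, and $\vartheta>1/2$ because $\tau<2$.
\end{proof}

\subsection{The projected problem}

Fix a radial function $0\le\chi\in C_c^\infty(B_1)$, $\chi\not\equiv0$, and let
\[
V=pW^{p-1},\qquad Y_0=\sum_j(\chi Z_0)(\cdot-\xi_j),\qquad Y_1=\sum_j(\chi\,e_j\cdot\nabla Q)(\cdot-\xi_j).
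\]

\begin{lemma}[Linear theory]\label{Lem.lin}
For small $\varepsilon$ and every $h\in X$ there is a unique $(g,c_0,c_1)\in X\times\RR^2$ such that
\begin{equation}\label{lin}
g-V\G g=h+c_0Y_0+c_1Y_1,\qquad\int\G g\,(\chi Z_i)(\cdot-\xi_1)=0\quad\mbox{for }i=0,1.
\end{equation}
Moreover $\|g\|+|c_0|+|c_1|\le C\|h\|$.
\end{lemma}

\begin{proof}
By \eqref{Gg} and \eqref{weights}, the map $g\mapsto V\G g$ is compact on $X$. By the Fredholm alternative on $X\times\RR^2$, it suffices to prove the estimate.

If the estimate fails, there is a sequence along which $\varepsilon\to0$, $\|h\|\to0$ and $\|g\|+|c_0|+|c_1|=1$. When $N\ge5$, $k$ may vary along it. By \eqref{Gg} and \eqref{sector}, up to a subsequence $c_i\to\bar c_i$ and $\G g(\xi_1+\cdot)\to\phi$ locally uniformly, where $|\phi|+\la y\ra|\nabla\phi|\le C\la y\ra^{-\sigma}$. Hence $\phi\in\dot H^1$, and
\[
-\Delta\phi-p_sQ^{p_s-1}\phi=\chi\,(\bar c_0Z_0+\bar c_1Z_1).
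\]
Testing with $Z_0$ and $Z_1$ gives $\bar c_0=\bar c_1=0$. By nondegeneracy and evenness, $\phi$ is a combination of $Z_0$ and $Z_1$. The orthogonality conditions then give $\phi=0$.

Thus, for each fixed $L$, $V\G g/\rho\to0$ uniformly on $\bigcup_jB_L(\xi_j)$. Outside these balls $|V\G g|\le CL^{-c}\rho$ by \eqref{weights}. Equation \eqref{lin} now gives $\|g\|\to0$, a contradiction.
\end{proof}

We look for a solution of \eqref{dualprof} of the form $F=W+\phi$ with $\phi=\G g$. Then
\[
v=W+\psi,\qquad\mbox{where}\qquad\psi=\phi-\mu\,y\cdot\nabla(W+\phi).
\]
The equation $-\Delta F=v_+^p+c_0Y_0+c_1Y_1$ is the first equation of \eqref{lin} with
\begin{equation}\label{hg}
h=h(g)=E_0+V(\psi-\phi)+\mathcal N,\qquad\mathcal N=(W+\psi)_+^p-W^p-V\psi.
\end{equation}

\begin{lemma}[Nonlinear projected problem]\label{Lem.nonlin}
For small $\varepsilon$ and $(R,\mu)$ as in \eqref{box}, problem \eqref{lin}--\eqref{hg} has a solution with $\|g\|+\|h(g)\|\le C\varepsilon^\vartheta$, which depends continuously on $(R,\mu)$.
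\end{lemma}

\begin{proof}
We have $|y|\,q_j\le2R$ and $|\mu|R\le\varepsilon$. Hence, by \eqref{Gg},
\begin{equation}\label{drift}
|\mu\,y\cdot\nabla Q_j|\le C\varepsilon\,Q_j,\qquad|\mu\,y\cdot\nabla\phi|\le C\varepsilon\|g\|\,\omega,\qquad|\psi|\le C(\varepsilon+\|g\|)\,\omega.
\end{equation}
Lemma \ref{Lem.err} then gives $\|h(0)\|\le C\varepsilon^\vartheta$. If $|\psi|\le\eta\,\omega$ with $\eta\le1$, then $|\partial_\psi\mathcal N|\le C\eta^{\min\{1,p-1\}}\omega^{p-1}$. By \eqref{weights} and \eqref{drift}, the map $h$ has Lipschitz constant $o(1)$ on the ball $\{\|g\|\le C_1\varepsilon^\vartheta\}$, for any fixed $C_1$. For $C_1$ large, its composition with the solution operator of Lemma \ref{Lem.lin} is a contraction of this ball.

For fixed $\varepsilon$ and $k$, the weights $\rho$ are uniformly equivalent to $\la y\ra^{-\sigma-2}$, and the contraction depends continuously on $(R,\mu)$ in the corresponding norm. So does its fixed point.
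\end{proof}

\subsection{The reduced equations}

Write $\widetilde Z_i=Z_i(\cdot-\xi_1)$, so that $|\widetilde Z_i|\le CQ_1$. We multiply \eqref{lin} by $\widetilde Z_i$, integrate, and use $\widetilde Z_i=\G(p_sQ_1^{p_s-1}\widetilde Z_i)$. This gives
\begin{equation}\label{Ii}
-\sum_{l=0,1}c_l\int Y_l\widetilde Z_i=I_i:=\int\Big[h(g)+\big(V-p_sQ_1^{p_s-1}\big)\phi\Big]\widetilde Z_i\,.
\end{equation}
The matrix on the left is ${\rm diag}(\int\chi Z_0^2,\int\chi Z_1^2)+O(\varepsilon)$. Therefore $c_0=c_1=0$ as soon as $I_0=I_1=0$.

\begin{lemma}[Expansion of the reduced equations]\label{Lem.red}
Uniformly on the set \eqref{box},
\[
I_0=-\frac{N-2}2\,a_N\Big(\int Q^{p_s}\Big)(S-S_N\varepsilon)+o(\varepsilon),\qquad I_1=-\mu R\,\|\nabla Z_1\|_2^2+o(\varepsilon).
\]
\end{lemma}

\begin{proof}
Let $B=B_{d/2}(\xi_1)\subset\Omega_1$.

\step{1}{The exterior of $B$.} By Lemma \ref{Lem.nonlin} and \eqref{weights}, the bracket in \eqref{Ii} is bounded by $C\varepsilon^\vartheta\rho$. By \eqref{conv} and \eqref{sums},
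\[
\int_{\RR^N\setminus B}\rho\,q_1^{N-2}\le\int_{\RR^N\setminus B}q_1^{N+\sigma}+C\sum_{j\ne1}|\xi_j-\xi_1|^{-\sigma}\le Cd^{-\sigma}\le C\varepsilon^{1/2}.
\]
Since $\vartheta>1/2$, this region contributes $o(\varepsilon)$.

\step{2}{Negligible terms in $B$.} In $B$, \eqref{sector} gives $\omega\le Cq_1^\sigma$ and $W'=W-Q_1\le C\varepsilon\le CQ_1$. In particular $W\asymp Q_1$. We have $|\mathcal N|\le CW^{p-2}\psi^2$ if $p\le2$, and $|\mathcal N|\le C(W^{p-2}\psi^2+|\psi|^p)$ if $p>2$. In both cases
\[
\int_B|\mathcal N\widetilde Z_i|\le C\varepsilon^{2\vartheta}\int_{\RR^N}\big(q_1^{4+2\sigma}+q_1^{p\sigma+N-2}\big)=o(\varepsilon).
\]
Next, $|V-p_sQ_1^{p_s-1}|\,Q_1\le C\varepsilon q_1^4$ in $B$. The last term of \eqref{Ii} therefore contributes at most
\[
C\varepsilon^{1+\vartheta}\int_Bq_1^{4+\sigma}\le C\varepsilon^{1+\vartheta}d^{\frac{N-2}2}=o(\varepsilon).
\]
Finally, $\int_B\sum_{j\ne1}Q_j^{p_s}|\widetilde Z_i|\le Cd^{-N-2}d^2=o(\varepsilon)$.

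\step{3}{The drift.} By \eqref{drift}, the parts of $V(\psi-\phi)$ that contain $\phi$ or $W'$ contribute $o(\varepsilon)$. Moreover $y\cdot\nabla Q_1=R\widetilde Z_1+(y-\xi_1)\cdot\nabla Q_1$, and $|\mu|\le\varepsilon/R=o(\varepsilon)$. Hence
\[
\int_BV(\psi-\phi)\widetilde Z_i=-\mu R\int p_sQ^{p_s-1}Z_1Z_i+o(\varepsilon).
\]
The last integral is $0$ for $i=0$, and it is $\|\nabla Z_1\|_2^2$ for $i=1$.

\step{4}{Interaction and excess of the power.} It remains to treat
\[
W^p-Q_1^{p_s}=(W^p-Q_1^p)+(Q_1^p-Q_1^{p_s}).
\]
Both terms are bounded by $C\varepsilon q_1^4$ in $B$, and $q_1^4\widetilde Z_i$ is integrable. Also $W'(\xi_1+y)=a_NS\,(1+o(1))$ locally uniformly in $y$. By dominated convergence,
\[
\int_B(W^p-Q_1^{p_s})\widetilde Z_i=a_NS\int p_sQ^{p_s-1}Z_i+\varepsilon\int Q^{p_s}(\log Q)Z_i+o(\varepsilon).
\]
For $i=1$ both integrals vanish by oddness. For $i=0$, let $Q_\lambda=\lambda^{\frac{N-2}2}Q(\lambda\,\cdot)$ and differentiate $\int Q_\lambda^{p_s}$ and $\int Q_\lambda^{p_s+1}\log Q_\lambda$ at $\lambda=1$. Since $\int Q^{p_s}Z_0=0$, we find
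\[
\int p_sQ^{p_s-1}Z_0=-\frac{N-2}2\int Q^{p_s},\qquad\int Q^{p_s}(\log Q)Z_0=\frac{N-2}{2(p_s+1)}\int Q^{p_s+1}.
\]
The lemma follows from the definition of $S_N$.
\end{proof}

\subsection{End of the proof of Theorem \ref{Thm.profiles}}

\step{1}{Existence.} In the variables $(S/\varepsilon,\mu R/\varepsilon)$ the set \eqref{box} is a fixed rectangle. By Lemma \ref{Lem.red}, for small $\varepsilon$ the function $I_0$ has opposite signs on one pair of opposite sides, and $I_1$ has opposite signs on the other pair. The Poincar\'e--Miranda theorem gives a point where $I_0=I_1=0$. At this point
\begin{equation}\label{Sval}
-\Delta F=v_+^p,\qquad v=F-\mu\,y\cdot\nabla F,\qquad L_kR^{2-N}=(S_N+o(1))\,\varepsilon.
\end{equation}
Since $|v-W|\le C\varepsilon^\vartheta$, the function $v$ has $k$ separated peaks and is not radial.

\step{2}{Decay and positivity.} In this step $\varepsilon$ and $k$ are fixed. We know that $F=\G v_+^p$ and $|v|\le C\la y\ra^{-\sigma}$. If $|v|\le C\la y\ra^{-a}$ and $2<ap<N$, then $F$ and $\la y\ra|\nabla F|$, hence also $|v|$, are bounded by $C\la y\ra^{-(ap-2)}$. The map $a\mapsto ap-2$ is expanding, and its fixed point $2/(p-1)$ is smaller than $\sigma$. After finitely many iterations, lowering $a$ slightly if $ap=N$, we reach $ap>N$. Then, for some $M>0$,
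\[
|y|^{N-2}F\to M,\qquad|y|^{N-2}\,y\cdot\nabla F\to-(N-2)M\qquad\mbox{as }|y|\to\infty.
\]
Thus $|y|^{N-2}v\to(1+(N-2)\mu)M$, which is positive because $|\mu|\le\varepsilon$.

By Schauder estimates $v\in C^2$, and
\[
-\Delta v+\mu p\,v_+^{p-1}\,y\cdot\nabla v=(1-2\mu)v_+^p\ge0.
\]
Since $v>0$ near infinity, the minimum principle gives $v>0$ everywhere. Hence $v$ is smooth, $v\asymp\la y\ra^{2-N}$, and \eqref{corr} defines a profile.

\step{3}{The exponent.} Lemma \ref{Lem.red} only gives $\mu R=o(\varepsilon)$, which does not even determine the sign of $\mu$. We use \eqref{identity} instead. By \eqref{conv} and \eqref{sums}, and since $2\sigma+2-N=2\tau$,
\begin{equation}\label{cross}
\sum_{i\ne j}\int\big(q_i^{\sigma+2}q_j^\sigma+q_i^{\sigma+1}q_j^{\sigma+1}\big)\le Ck\,d^{-2\tau},\qquad\int\rho\,\omega+\int\Big(\sum_jq_j^{\sigma+1}\Big)^2\le Ck.
\end{equation}
Writing $v^{p+1}=(\sum_jQ_j^{p_s}+g)(W+\psi)$, we obtain
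\[
\int v^{p+1}=k\Big(\int Q^{p_s+1}+o(1)\Big).
\]
Since $|y|\rho\le2R\sum_jq_j^{\sigma+1}$, \eqref{hardy} and \eqref{cross} give $\|\nabla\Lambda\phi\|_2^2\le C\varepsilon^{2\vartheta}kR^2$. On the other hand,
\[
\Lambda Q_j=Z_0(\cdot-\xi_j)+R\,e_j\cdot\nabla Q_j,\qquad|(\Lambda Q_i,\Lambda Q_j)_D|\le CR^2\int q_i^{N+2}q_j^{N-2}.
\]
Using \eqref{cross} again and $R\to\infty$, we get $\|\nabla\Lambda F\|_2^2=kR^2(\|\nabla Z_1\|_2^2+o(1))$. The coefficient on the right of \eqref{identity} equals $\frac{(N-2)\varepsilon}{2(p+1)}$. Therefore
\[
\mu=\bigg(\frac{(N-2)\int Q^{p_s+1}}{2(p_s+1)\|\nabla Z_1\|_2^2}+o(1)\bigg)\frac\varepsilon{R^2}\,.
\]
We insert the value of $R$ from \eqref{Sval}, and recall that $\beta=\mu A$ with $A\to1/(1-m_s)$. This proves \eqref{betak}.\hfill\qed

\section{From profiles to solutions. Proof of Theorems \ref{Thm.real} and \ref{Thm.rates}}

Fix $\Omega$, $\Sigma$ and $f$ as in Theorem \ref{Thm.real}. By Lemma \ref{Lem.id}, $\beta>0$. We place the extinction time at $t=0$ and write
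\[
h=-t,\qquad\ell=h^\beta,\qquad y=z/\ell,\qquad\U=h^\alpha f(y),\qquad P=h^A(\G f)(y),
\]
where $A=\alpha+2\beta=\alpha m+1$. As functions of $(t,z)$, they satisfy $P_t=-\U^m$ and $-\Delta_zP=\U$. Moreover $|\partial_t\U^m|\le C\,\U^m/h$ by \eqref{decay}. In case (S2) all functions on $\Omega$ are taken invariant under rotations of $x'$. On functions of $z$ we have $\Delta_x=\Delta_z$ in case (S1), and $\Delta_x=\Delta_z+\frac{N-n}{r_0+z_1}\partial_{z_1}$ in case (S2).

\subsection{Green function estimates and the equation for the error}

Fix exponents
\[
\max\{nm,n-3\}<s<s'<n-2,\qquad\nu=n-2-s\in(0,1).
\]
Then $sp>n>s+2$, so that $s(p-1)>2$. Fix $r_1>0$ such that $\{|z|\le4r_1\}\subset\Omega$, with $4r_1<r_0$ in case (S2). Let $\chi(z)$ be a smooth cutoff with $0\le\chi\le1$, equal to $1$ for $|z|\le r_1$ and supported in $|z|\le2r_1$. Our barriers are the potentials
\[
\Psi_\ell=\GO\big(\ell^{-2}\la y\ra^{-s-2}\big),\qquad\Psi'_\ell=\GO\big(\ell^{-2}\la y\ra^{-s'-2}\big).
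\]

\begin{lemma}[Green function estimates]\label{Lem.Green}
The following hold for $\ell\le1$, with constants independent of $\ell$.
\begin{enumerate}
\item[\rm(i)] $\Psi_\ell\le C\la y\ra^{-s}$ in $\Omega$, and $\Psi_\ell\ge c\la y\ra^{-s}$ for $|z|\le2r_1$. The same holds for $\Psi'_\ell$ with $s'$ in place of $s$.
\item[\rm(ii)] If $1\le L\le r_1/\ell$, then $\Psi'_\ell\le CL^{s-s'}\Psi_\ell$ on $\{|y|\ge L\}$.
\item[\rm(iii)] If $w\in C^2(\RR^n)$ satisfies \eqref{decay} and $w_\ell=w(z/\ell)$, then $|\GO(-\chi\Delta_zw_\ell)-\chi w_\ell|\le C\ell^\nu\Psi_\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For the lower bound we integrate only over the ball of radius $c(\ell+|z|)$ around $x$, where the Green function is comparable to $|x-\tilde x|^{2-N}$.

For the upper bound we estimate the Green function by $C|x-\tilde x|^{2-N}$ and split the source. Its part in $\{|\tilde z|>3r_1\}$ is at most $C\ell^s\la\tilde x\ra^{-s-2}$, so its potential is at most $C\ell^s\la x\ra^{-s}$. The remaining part has mass at most $C\ell^s$, which gives the bound for $|z|\ge4r_1$. For $|z|\le4r_1$ the estimate reduces to $\G\la\cdot\ra^{-s-2}\le C\la\cdot\ra^{-s}$ in $\RR^n$. In case (S2) this reduction uses that the mean of $|x-\tilde x|^{2-N}$ over the rotations of $\tilde x'$ is at most $C|z-\tilde z|^{2-n}$.

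(ii) The inequality holds on $\{|y|=L\}$ by (i), and it holds between the two sources on $\{|y|>L\}$. The maximum principle concludes.

(iii) We have $\chi w_\ell=\GO(-\Delta_x(\chi w_\ell))$. On the support of $\chi$ we have $\ell\la y\ra\le C$, and
\[
|\Delta_x(\chi w_\ell)-\chi\Delta_zw_\ell|\le C\ell^{-1}\la y\ra^{1-n}=C\ell\la y\ra^{1-\nu}\,\ell^{-2}\la y\ra^{-s-2}\le C\ell^\nu\,\ell^{-2}\la y\ra^{-s-2}.\qedhere
\]
\end{proof}

We compare the potential $U$ of a solution with $\PP=\GO(\chi\U)$. Since $f\le C\la y\ra^{-s-2}$, and by Lemma \ref{Lem.Green}(iii) with $w=\G f$,
\begin{equation}\label{Pref}
\PP\le Ch^A\Psi_\ell,\qquad|\PP-\chi P|\le C\ell^\nu h^A\Psi_\ell.
\end{equation}
Let $E=U-\PP$, so that $-\Delta E=u-\chi\U$. As long as $u$ has not vanished, \eqref{dual} gives
\begin{equation}\label{Eeq}
E_t=a\,\Delta E+r,\qquad a=\frac{u^m-(\chi\U)^m}{u-\chi\U},\qquad r=\GO(-\chi\Delta_z\U^m)-\chi^m\U^m,
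\end{equation}
with $a=mu^{m-1}$ where $u=\chi\U$. By the concavity of the power $m$, and by Lemma \ref{Lem.Green} with $w=f^m$,
\begin{equation}\label{abounds}
m\max\{u,\U\}^{m-1}\le a\le(\chi\U)^{m-1},\qquad|r|\le C\ell^\nu h^{A-1}\Psi_\ell.
\end{equation}

\subsection{Linearization over one time step}

Let $\mathcal X$ be the space of continuous functions $\zeta$ on $\RR^n$ such that $\la y\ra^s\zeta\to0$ at infinity, with norm $\|\zeta\|=\sup\la y\ra^s|\zeta|$. Note that $-\Delta\la y\ra^{-s}\ge c\la y\ra^{-s-2}$. By exhaustion with balls and the maximum principle, for $\zeta\in\mathcal X$ the problem
\begin{equation}\label{linear}
Z_t=m\,\U^{m-1}\Delta Z\quad\mbox{in }(-1,-\tfrac12]\times\RR^n,\qquad Z(-1)=\zeta,
\end{equation}
has a unique continuous solution that vanishes at infinity uniformly in $t$. It satisfies $|Z|\le\|\zeta\|\la\cdot\ra^{-s}$. We define
\[
(\mathcal M\zeta)(y)=2^AZ(-\tfrac12,2^{-\beta}y).
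\]

\begin{lemma}\label{Lem.compact}
The operator $\mathcal M$ is compact on $\mathcal X$.
\end{lemma}

\begin{proof}
Let $\|\zeta\|\le1$. Interior estimates give local equicontinuity of $Z(-\frac12)$. The coefficient in \eqref{linear} grows faster than $|y|^2$. Hence, for every $L>0$, the function $e^{-L(t+1)}\la y\ra^{-s}$ is a supersolution outside some ball. Comparison outside that ball gives $|Z(-\frac12,y)|\le e^{-L/2}\la y\ra^{-s}+C_L\la y\ra^{-s'}$. Thus $\la y\ra^s\mathcal M\zeta\to0$ at infinity, uniformly in $\zeta$.
\end{proof}

Given $h_0\in(0,1)$, set $h_i=2^{-i}h_0$, $t_i=-h_i$, $\ell_i=h_i^\beta$ and $\Psi_i=\Psi_{\ell_i}$. We measure the error at time $t_i$ by a number and by an element of $\mathcal X$:
\[
\E_i=\sup_\Omega\frac{|E(t_i)|}{h_i^A\Psi_i}\,,\qquad\zeta_i(y)=h_i^{-A}\,(\chi E(t_i))\big|_{z=\ell_iy}\,.
\]

\begin{lemma}[One step]\label{Lem.step}
Consider a sequence of solutions, each defined from a time $t_i$ on, and a sequence of numbers $\delta\to0$, such that $\E_i=O(\delta)$ and $\ell_i^\nu=o(\delta)$. There are constants $C,C_0$, independent of the sequence, such that far enough along it the following hold.
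\begin{enumerate}
\item[\rm(i)] The solution does not vanish on $[t_i,t_{i+1}]$, and there $|E|\le(\E_i+C\ell_i^\nu)h_i^A\Psi_i$.
\item[\rm(ii)] The sequence $\zeta_{i+1}/\delta$ is precompact in $\mathcal X$, and $\E_{i+1}\le C_0\|\zeta_{i+1}\|+o(\delta)$.
\item[\rm(iii)] If $\zeta_i/\delta\to\zeta$ in $\mathcal X$, then $\zeta_{i+1}/\delta\to\mathcal M\zeta$ in $\mathcal X$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $[t_i,t_{i+1}]$ we have $h\asymp h_i$ and $\Psi_\ell\asymp\Psi_i$. In this proof $y=z/\ell_i$.

\step{1}{Proof of {\rm(i)}.} The function $\Psi_i$ is superharmonic. By \eqref{abounds}, $(\E_i+C\ell_i^\nu\frac{t-t_i}{h_i})h_i^A\Psi_i$ is then a supersolution of the equations satisfied by $\pm E$. Since $E$ vanishes on $\partial\Omega$ or at infinity, the bound holds as long as $u$ has not vanished. Together with \eqref{Pref} it gives $U\ge c\,h_i^A$ on $\Sigma$, so $u$ cannot vanish on $[t_i,t_{i+1}]$.

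\step{2}{The tail.} Let $t'$ be the midpoint of $[t_i,t_{i+1}]$. For $t\in[t',t_{i+1}]$, Lemma \ref{Lem.point} gives
\[
u^m(t)\le C\,U(t_i)/h_i\le Ch_i^{\alpha m}\la y\ra^{-s}.
\]
Since $\alpha(m-1)=2\beta-1$, \eqref{abounds} gives $a\ge c\,h_i^{-1}\ell_i^2\la y\ra^{s(p-1)}$. Therefore
\[
-a\,\Delta\Psi_i\ge c\,h_i^{-1}\la y\ra^{s(p-1)-2}\,\Psi_i.
\]
Given $L>0$, the right-hand side exceeds $L\Psi_i/h_i$ on a set $\{|y|\ge R_L\}$. Comparison on $[t',t_{i+1}]\times\{|y|\ge R_L\}$, using (i) on the parabolic boundary, gives
\[
h_i^{-A}|E(t)|\le C\delta\,e^{-L(t-t')/h_i}\Psi_i+C_L\,\delta\,\Psi'_{\ell_i}+C\ell_i^\nu\,\frac{t-t'}{h_i}\,\Psi_i\,,
\]
where $C$ does not depend on $L$. We take $L$ large and then use Lemma \ref{Lem.Green}(ii). For every $\eta>0$ we find $R_\eta$ such that, far enough along the sequence,
\begin{equation}\label{tight}
|E(t_{i+1})|\le\eta\,\delta\,h_i^A\Psi_i\qquad\mbox{on }\{|y|\ge R_\eta\}.
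\end{equation}

\step{3}{The core.} In the variables $\tilde t=t/h_i\in[-1,-\frac12]$ and $y$, let $\tilde u=h_i^{-\alpha}u$, $\widetilde U=h_i^{-A}U$ and $\widetilde Z=\delta^{-1}h_i^{-A}E$. By (i) and \eqref{Pref}, $|\widetilde Z|\le C\la y\ra^{-s}$ and $\widetilde U\to P$ locally uniformly. We pass to the limit in \eqref{point} with $\tau$ fixed, and then let $\tau\to0$. This shows that $\tilde u\to\U$ locally uniformly in $(-1,-\frac12)\times\RR^n$. Lemma \ref{Lem.point} also gives $\tilde u^m\le C/(\tilde t+1)$.

On bounded sets of $y$, \eqref{Eeq} becomes
\[
\widetilde Z_{\tilde t}=\tilde a\,\big(\Delta_y\widetilde Z+O(\ell_i)\,\partial_{y_1}\widetilde Z\big)+o(1),\qquad\tilde a=\frac{\tilde u^m-\U^m}{\tilde u-\U}\,.
\]
By \eqref{abounds}, $\tilde a$ is bounded above on compact subsets of $[-1,-\frac12]\times\RR^n$, and bounded away from zero on compact subsets of $(-1,-\frac12]\times\RR^n$. In the interior it converges locally uniformly to $m\,\U^{m-1}$. By the Krylov--Safonov H\"older estimate \cite{KS}, a subsequence of $\widetilde Z$ converges locally uniformly on $(-1,-\frac12]\times\RR^n$. The limit $Z$ is a viscosity solution, hence a classical solution, of the equation in \eqref{linear}. Together with \eqref{tight} and Lemma \ref{Lem.Green}(i), this proves (ii).

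\step{4}{Proof of {\rm(iii)}.} Now $\widetilde Z(-1)\to\zeta$ locally uniformly. Fix $y_0$ and $\eta>0$. Since $\tilde a$ is bounded above, for suitable constants the functions
\[
\zeta(y_0)\pm\Big(\eta+C_\eta\big(|y-y_0|^2+C(\tilde t+1)\big)\Big)
\]
are barriers for $\widetilde Z$ on $[-1,-\frac12]\times B_1(y_0)$, far enough along the sequence. Hence every limit $Z$ takes the datum $\zeta$ continuously. It is therefore the solution of \eqref{linear}, and (iii) follows from (ii).
\end{proof}

By (i), the lemma can be applied on two consecutive steps. Arguing by contradiction, we obtain the following uniform statement. Given $K,\eta'>0$ and a compact set $\mathcal K\subset\mathcal X$, there is $\delta_*>0$ such that the conditions $\delta\le\delta_*$, $\ell_i^\nu\le\delta_*\delta$ and $\E_i\le K\delta$ imply the conclusion (i) and
\begin{equation}\label{two}
\E_{i+1}\le C_0\|\zeta_{i+1}\|+\eta'\delta,\qquad\|\zeta_{i+2}-\mathcal M\zeta_{i+1}\|\le\eta'\delta.
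\end{equation}
If in addition $\zeta_i/\delta\in\mathcal K$, then also
\begin{equation}\label{first}
\|\zeta_{i+1}-\mathcal M\zeta_i\|\le\eta'\delta.
\end{equation}

\subsection{Proof of Theorem \ref{Thm.real}}

\step{1}{A finite dimensional family of data.} By Lemma \ref{Lem.compact} we can choose $\lambda\in(2^{-\beta\nu},1)$ such that $\mathcal M$ has no spectrum of modulus $\lambda$. Let $\Pi$ be the spectral projection onto the finite dimensional space $\mathcal X_+$ that corresponds to the eigenvalues of modulus larger than $\lambda$. We pass to an equivalent norm such that $\|\zeta\|=\max\{\|\Pi\zeta\|,\|\zeta-\Pi\zeta\|\}$ and, for some $\eta\in(0,\lambda/2)$,
\begin{equation}\label{split}
\|\mathcal M\zeta\|\ge(\lambda+2\eta)\|\zeta\|\quad\mbox{on }\mathcal X_+,\qquad\|\mathcal M\zeta\|\le(\lambda-2\eta)\|\zeta\|\quad\mbox{on }\ker\Pi.
\end{equation}
The space $C_c^\infty(\RR^n)$ is dense in $\mathcal X$. Hence there is a linear map $J:\mathcal X_+\to C^\infty_c(\RR^n)$ with $\Pi Jb=b$ and $\|Jb-b\|\le\|b\|$, so that $\|Jb\|=\|b\|$.

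For $b\in\mathcal X_+$ with $\|b\|\le\delta_0$, consider the solution with datum
\[
u(t_0)=\chi\,\U(t_0)-\Delta_x\big[h_0^A\,(Jb)(z/\ell_0)\big].
\]
The last term is $O(\delta_0h_0^\alpha)$ and is supported in a fixed bounded set of $y$. For small $\delta_0$ and $h_0$, the datum is therefore nonnegative and belongs to $C_c^\infty(\Omega)$. Moreover $E(t_0)=h_0^A(Jb)(z/\ell_0)$. Hence $\zeta_0=Jb$ and, enlarging $C_0$ if necessary, $\E_0\le C_0\delta_0$. By the $L^1$ contraction and the $L^\infty$ bound, each $\zeta_i$ depends continuously on $b$.

We use \eqref{two} and \eqref{first} with $K=C_0+1$, $\eta'=\eta\lambda$ and $\mathcal K=\{Jb:\|b\|\le1\}$. Fix $\delta_0\le\delta_*$, and then $h_0$ such that $\ell_0^\nu\le\delta_*\delta_0$. Let $\delta_i=\lambda^i\delta_0$. Since $\lambda>2^{-\beta\nu}$, we have $\ell_i^\nu\le\delta_*\delta_i$ for all $i$.

\step{2}{Only the unstable part has to be controlled.} We claim that if $\|\Pi\zeta_l\|\le\delta_l$ for all $l\le i$, then
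\begin{equation}\label{claim}
\|\zeta_i\|\le\delta_i,\qquad\E_i\le K\delta_i,\qquad\|\zeta_{i+1}-\mathcal M\zeta_i\|\le\eta\,\delta_i.
\end{equation}
For $i=0$ this follows from Step 1 and \eqref{first}. Suppose that \eqref{claim} holds for $i$ and that $\|\Pi\zeta_{i+1}\|\le\delta_{i+1}$. By \eqref{split}, $\|\zeta_{i+1}-\Pi\zeta_{i+1}\|\le(\lambda-\eta)\delta_i$, so $\|\zeta_{i+1}\|\le\delta_{i+1}$. The other two inequalities for $i+1$ follow from \eqref{two} with $\delta=\delta_i$.

\step{3}{Choice of the datum.} If $\mathcal X_+=\{0\}$ there is nothing to choose. Otherwise, define the open sets
\[
D_0=\{b\in\mathcal X_+:\|b\|<\delta_0\},\qquad D_{i+1}=\{b\in D_i:\|\Pi\zeta_{i+1}\|<\delta_{i+1}\}.
\]
We prove by induction that $\|\Pi\zeta_i\|=\delta_i$ on $\partial D_i$, and that the Brouwer degree $\deg(\Pi\zeta_i,D_i,0)$ is not zero. For $i=0$ the map is the identity.

Assume the statement for $i$. By Step 2, \eqref{claim} holds on $\overline{D_i}$. By \eqref{split}, at every point of $\partial D_i$ the segment joining $\Pi\zeta_{i+1}$ and $\mathcal M\Pi\zeta_i$ stays at distance at least $(\lambda+\eta)\delta_i>\delta_{i+1}$ from the origin. Hence $\overline{D_{i+1}}\subset D_i$, and $\|\Pi\zeta_{i+1}\|=\delta_{i+1}$ on $\partial D_{i+1}$. Since $\mathcal M$ is invertible on $\mathcal X_+$, excision and homotopy give
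\[
\deg(\Pi\zeta_{i+1},D_{i+1},0)=\deg(\Pi\zeta_{i+1},D_i,0)=\deg(\mathcal M\Pi\zeta_i,D_i,0)\ne0.
\]
The sets $\overline{D_i}$ are thus nonempty, compact and nested. We choose $b$ in their intersection.

\step{4}{From the potential back to the solution.} For this $b$ we have $\E_i\le K\delta_0\lambda^i$ for all $i$. Define $\gamma>0$ by $\lambda=2^{-2\gamma}$, so that $\ell^\nu\le h^{2\gamma}$. Lemma \ref{Lem.step}(i), Lemma \ref{Lem.Green}(i) and \eqref{Pref} give
\[
|U-\chi P|\le Ch^{A+2\gamma}\qquad\mbox{in }[t_0,0)\times\Omega.
\]
In particular, $u$ vanishes exactly at $t=0$. For small $h$ we apply \eqref{point} with $\tau=h^{1+\gamma}$. The prefactors are $1+O(h^\gamma)$, and both difference quotients of $P$ equal $\U^m+O(h^{A-1+\gamma})$. Hence
\[
|u^m-\chi\,\U^m|\le Ch^{\alpha m+\gamma}.
\]
Also $(1-\chi)\U^m\le C\ell^{n-2}h^{\alpha m}\le Ch^{\alpha m+\gamma}$. We divide by $h^{\alpha m}$ and use that the power $p>1$ is Lipschitz on bounded sets. After a translation in time, this is \eqref{real} with $T=h_0$.\hfill\qed

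\subsection{Proof of Theorem \ref{Thm.rates}}

Since $\beta>0$, \eqref{real} implies that $(T-t)^{-\alpha}\|u(t)\|_\infty\to\|f\|_\infty$. Thus each profile admitted in Theorem \ref{Thm.real} contributes the number $\frac{1-2\beta}{1-m}$ to $\mathcal A(\Omega,m)$.

(i) Choose $m_0$ such that Theorem \ref{Thm.profiles} applies for all $k$, with $|o(1)|\le\mathsf c_N/2$ in \eqref{betak}. For fixed $m\in(m_0,m_s)$ we have $\beta_k>0$, and $\beta_k\to0$ because $L_k\to\infty$. We extract a strictly decreasing subsequence and apply Theorem \ref{Thm.real} in case (S1).

(ii) Choose $K$ values of $k$ for which the numbers $L_k$ are different. By \eqref{betak}, the corresponding exponents are different for small $\varepsilon$. We conclude as in (i).

(iii) The condition $n>\frac{2(1+m)}{1-m}$ means that $m<\frac{n-2}{n+2}$, and it forces $n\ge3$. It holds for $n=N$ and for $n=N-1$. We apply Theorem \ref{Thm.real} to the radial profiles of Theorem \ref{Thm.PZ}, in case (S1) if $n=N$ and in case (S2) if $n<N$. The exponents are different by Lemma \ref{Lem.mono} below.\hfill\qed

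\section{Appendix. The radial exponent}

\begin{lemma}[Monotonicity in the dimension]\label{Lem.mono}
If $3\le n<\tilde n$ and $0<m<\frac{n-2}{n+2}$, then $\beta_\rad(n)<\beta_\rad(\tilde n)$.
\end{lemma}

\begin{proof}
By \eqref{corr}, $\beta$ is an increasing function of $\mu$, so we work with \eqref{dualprof}. Let $F(r)$ be the radial solution in dimension $n$. By Lemma \ref{Lem.id}, $0<\mu<1/2$. At every critical point of $v$ we have $\Delta v=-(1-2\mu)v^p<0$, so $v$ is strictly decreasing. Let $\theta=\frac2{p-1}\in(0,n-2)$, and set
\[
x=-\frac{rF'}F,\qquad Y=r^2F^{p-1},\qquad w=-\frac{r\,v^p}{F'}=\frac{Y(1+\mu x)^p}x\,.
\]
Since $-r^{n-1}F'=\int_0^rv^p\varrho^{n-1}d\varrho$ and $v$ decreases, we have $0<w<n$. Since $r^{n-2}F$ has positive derivative, we have $0<x<n-2$. The pair $(x,w)$ tends to $(0,n)$ as $r\to0$ and to $(n-2,0)$ as $r\to\infty$. Denoting $r\,\frac{d}{dr}$ by a dot,
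\begin{equation}\label{plane}
\dot x=x(x-n+2+w)=Y(1+\mu x)^p-x(n-2-x),\qquad\dot Y=(p-1)(\theta-x)Y.
\end{equation}

\step{1}{We have $\dot x>0$.} This is true for small $r$. Suppose that $\dot x$ first vanishes at a point $(x_1,Y_1)$. This point is not an equilibrium, so there $\ddot x=\dot Y(1+\mu x)^p$ is nonzero, hence negative. The orbit then enters the region of $\{0<x<x_1,\ Y>0\}$ that lies below its own initial arc. It cannot cross that arc, and $\dot x<0$ on the segment $\{x=x_1,\ Y<Y_1\}$. So $x\le x_1<n-2$ for all larger $r$, a contradiction.

\step{2}{The function $w$ is decreasing.} From \eqref{plane} we compute
\[
\dot w=-\frac{w\,H}{1+\mu x}\,,\qquad H=p(1-2\mu)x+(n-w)\big((p-1)\mu x-1\big).
\]
At a zero of $H$ we have $\dot H=\big(p(1-2\mu)+(p-1)\mu(n-w)\big)\dot x>0$. Since $w<n=w(0^+)$, the function $H$ is positive at arbitrarily small radii. Hence it is positive everywhere.

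\step{3}{Comparison.} By Step 1 we may use $x$ as the independent variable. Let
\[
\mathcal L=\log\big(Y(1+\mu\theta)^p\big),\qquad g_\mu(x)=\Big(\frac{1+\mu x}{1+\mu\theta}\Big)^p.
\]
Then
\[
\frac{d\mathcal L}{dx}=\frac{(p-1)(\theta-x)}{x\,D},\qquad D=x-n+2+w>0,\qquad w=\frac{e^{\mathcal L}g_\mu}{x}\,.
\]
We mark with a tilde the same objects in dimension $\tilde n=n+j$, and we suppose by contradiction that $\tilde\mu\le\mu$. Then $g_{\tilde\mu}\ge g_\mu$ for $x\le\theta$, and $g_{\tilde\mu}\le g_\mu$ for $x\ge\theta$. Let $c=\log(1+j/w(\theta))$. As $x\to0$,
\[
\limsup\,(\widetilde{\mathcal L}-\mathcal L)\le\log(1+j/n)<c.
\]
Substitute $\mathcal L+c$ for $\widetilde{\mathcal L}$ in the formulas for $\tilde w$ and $\widetilde D$. By Step 2, this gives $\tilde w\ge w+j$ and $\widetilde D\ge D$ for $x\le\theta$, and the reverse inequalities for $x\ge\theta$. Near a point where $\widetilde{\mathcal L}=\mathcal L+c$, the equation of $\widetilde{\mathcal L}$ is regular, and these inequalities say that $\mathcal L+c$ is a supersolution of it. Hence $\widetilde{\mathcal L}\le\mathcal L+c$ on $(0,n-2)$.

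It follows that $0<\widetilde D\le D$ on $(\theta,n-2)$. But $D\to0$ as $x\to n-2$, while $\widetilde D$ is continuous and positive at $x=n-2<\tilde n-2$. This contradiction proves the lemma.
\end{proof}

\begin{remark}[Size of the radial exponent]\label{Rem.rad}
Let $n=N$ and $p=p_s+\varepsilon$ with $0<\varepsilon\le1$. For the radial solution, $v\ge F$ and $v$ is decreasing, so $F=\G v^p\ge c\,r^2v^p$. By \eqref{hardy},
\[
\|\nabla\Lambda F\|_2^2\le C\int r^2v^{2p}\le C\int v^pF\le C\int v^{p+1},
\]
with $C=C(N)$. Then \eqref{identity} gives $\beta_\rad(N)\ge\mu\ge c\,\varepsilon$.
\end{remark}

\end{document}
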